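\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\al}{\alpha}
\newcommand{\ba}{{\boldsymbol{\alpha}}}
\newcommand{\bb}{{\boldsymbol{\beta}}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ot}{\otimes}
\newcommand{\slth}{\widehat{\mathfrak{sl}}_2}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\infp}[1]{(#1;q^4)_\infty}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

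\begin{document}

\title[Completeness of spinon states]
{Completeness of the spinon states\\
created by level $\ell$ intertwiners for $U_q(\slth)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Fourier modes of the two-dimensional type II
intertwiners for $U_q(\slth)$ are bounded operators, for every level
$\ell\ge1$ and every $-1<q<0$. We then prove the conjecture that the
multi-spinon states they create are orthonormal and complete in the
tensor product of the level $\ell$ and level $-\ell$ modules.
This gives the full spectral decomposition of the infinite spin
$\ell/2$ XXZ chain throughout its massive antiferromagnetic regime.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

Our purpose is to prove that the type II intertwiners for $U_q(\slth)$
create all the excited states of the antiferromagnetic XXZ chain and
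of its integrable analogues of higher spin.

Intertwiners of types I and II were used to diagonalize these chains
in~\cite{DFJMN} for spin $1/2$ and in~\cite{IIJMNT} for spin $\ell/2$.
There the space of states is the sum of the products
$V(\la_b)\ot V(\la_a)^*$, where $\la_a=(\ell-a)\La_0+a\La_1$.
Type I intertwiners give the transfer matrix, and type II intertwiners
create eigenvectors, the multi-spinon states. That no other states
exist is the basic conjecture of the method
(see also~\cite[Chapter 7]{JM}). It asserts that the Hilbert space
completion of $V(\la_b)\ot V(\la_a)^*$ is
\begin{equation}\label{eq:main}
\bigoplus_{n\ge0}\ \int^{\oplus}_{0<\theta_1<\dots<\theta_n<\pi}
V_{e^{i\theta_1}}\ot\dots\ot V_{e^{i\theta_n}}\ot\C^{N_n(b,a)}\;d\theta .
\end{equation}
Here $V_\xi$ is the two-dimensional evaluation module, and $N_n(b,a)$
counts the walks of $n$ unit steps from $a$ to $b$ in $\{0,\dots,\ell\}$.
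The expansion of correlation functions in form factors rests on this
statement. We prove it for all $\ell\ge1$ and all $-1<q<0$
(Theorem~\ref{thm:main}). We also show that, for $a=b$, it is the
spectral decomposition of the Hamiltonian of the infinite chain in a
ground state representation (Theorem~\ref{thm:chain}).

The proof begins with a quadratic relation at level $1$ whose
coefficients are all nonnegative. It implies that the modes of the type II
intertwiners are bounded. Next we compute scalar products of
multi-spinon states. On extremal components they are unchanged when all
mode numbers are translated, and after translation to infinity they
reduce to residues. Finally, the modes act irreducibly on
$\bigoplus_a V(\la_a)$, and this forces completeness.
No trace has to be evaluated, and no form factor has to be estimated.

The particle picture is due to Faddeev and Takhtajan~\cite{FT} for spin
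$1/2$ and to Reshetikhin~\cite{Re} for higher spin. Its crystal limit
$q=0$ was studied in~\cite{DFJMN,IIJMNT,NY}. An algebraic counterpart
at level $1$, with a filtration in place of a direct integral, is given
in~\cite{FJKMMT}. Type I intertwiners of level $1$ were treated as Hilbert
space operators in~\cite{Et}. For the Heisenberg ferromagnet, whose
ground state is a product vector, completeness was proved in~\cite{BT}.
We know of no earlier proof of~\eqref{eq:main}, even for $\ell=1$.

Several ideas come from elsewhere. Feigin, Hong and Miwa~\cite{FHM}
expressed extremal components of level $\ell$ intertwiners through a
translation operator, and this suggested our use of translations.
Bounding higher level fields by compressing level $1$ fields is
Wassermann's method for $q=1$~\cite{Wa}. The operators of
Lemma~\ref{lem:wick} are lattice analogues of the wedge-local fields of
Schroer and Lechner~\cite{Sc,Le}, and the transfer matrix acts on them
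like the endomorphisms of Longo and Witten~\cite{LW}.
We make no claim about algebras of higher rank, and we do not classify
the ground states of the chain.

Section~\ref{sec:2} fixes notation. Section~\ref{sec:3} proves the
boundedness, and Section~\ref{sec:4} builds the Fock space of spinons.
The conjecture is proved in Section~\ref{sec:5} and applied to the spin
chain in Section~\ref{sec:6}. The formulas for intertwiners that we
quote are collected in Propositions~\ref{pr:II} and~\ref{pr:I}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Unitary modules and intertwiners}\label{sec:2}

Fix $\ell\ge1$ and $-1<q<0$, and put $x=-q$. We write
$[n]=(q^n-q^{-n})/(q-q^{-1})$ and $(z;p)_\infty=\prod_{k\ge0}(1-zp^k)$.
The unit circle is $\T$, and integrals over $\T^n$ use the Haar
probability measure. Inner products are antilinear in the first argument.

\subsection{Unitary modules}

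Let $U=U_q'(\slth)$, with generators $e_i,f_i,t_i^{\pm1}$ $(i=0,1)$.
We use the coproduct of~\cite{JM}, which is opposite to that of~\cite{FHM}:
\[
\Delta(e_i)=e_i\ot1+t_i\ot e_i,\quad
\Delta(f_i)=f_i\ot t_i^{-1}+1\ot f_i,\quad
\Delta(t_i)=t_i\ot t_i.
\]
The formulas $e_i^*=qt_if_i$ and $t_i^*=t_i$ define an antilinear
anti-involution compatible with $\Delta$. A module is \emph{unitary} if it
has a positive definite inner product for which $u^*$ is adjoint to $u$.
Tensor products of unitary modules are unitary.

The evaluation module $V^{(k)}_\zeta$ has a basis $v_0,\dots,v_k$ with
$t_1v_j=t_0^{-1}v_j=q^{k-2j}v_j$ and
\[
\zeta f_1v_j=\zeta^{-1}e_0v_j=[j+1]v_{j+1},\qquad
\zeta^{-1}e_1v_j=\zeta f_0v_j=[k-j+1]v_{j-1}.
\]
For $\zeta\in\T$ it is unitary, with an inner product independent of
$\zeta$, and tensor products of such modules are irreducible~\cite{CP}.
We write $V_\xi=V^{(1)}_\xi$, with orthonormal basis $v_+=v_0$, $v_-=v_1$.

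The integers $a=0,\dots,\ell$ are called \emph{heights}. Let $\ket a$ be
the highest weight vector of the irreducible module $V(\la_a)$.
This module is unitary, with $\ket a$ of norm $1$. Indeed, its
contravariant form is nondegenerate for all $-1<q<0$, and on each weight
space it is an even power of $q$ times the form of~\cite{Ka}, which is
positive near $q=0$.

Let $D$ be the principal degree, so that $D\ket a=0$ and $[D,f_i]=f_i$.
The subspace of degree $d$ has dimension $e^{O(\sqrt d)}$, and the
eigenvalues of $t_i$ on it are $q^w$ with $w=O(\sqrt d)$.
By $U_q(\mathfrak{sl}_2)$ theory, each generator of $U$ has norm
$e^{O(\sqrt d)}$ on this subspace.

\subsection{The space of states}

Let $\cH_a$ be the Hilbert completion of $V(\la_a)$, let
$\cH=\bigoplus_a\cH_a$, and let $1_a$ be the projection onto $\cH_a$. Put
\[
\chi_a=\tr_{\cH_a}x^{2D},\qquad \rho=\sum_a\chi_a^{-1}x^{2D}1_a.
\]
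A \emph{matrix} is a linear map from $\bigoplus_aV(\la_a)$ to the direct
product of its homogeneous subspaces. Its \emph{entries} are the numbers
$\langle v',Av\rangle$ with $v,v'$ homogeneous. The algebra $U$ acts on
matrices by the adjoint action:
\begin{equation}\label{eq:ad}
\ad(t_i)A=t_iAt_i^{-1},\qquad
\ad(y)A=yA-t_iAt_i^{-1}y\quad(y=e_i,e_i^*).
\end{equation}

\begin{defi}
The \emph{space of states} $\cF$ is the Hilbert space of matrices of
finite norm for $(A,B)=\tr(\rho A^*B)$. We set $\cF_{ba}=1_b\cF1_a$.
\end{defi}

Thus $\cF_{ba}$ is the completion of $V(\la_b)\ot V(\la_a)^*$.
The map $A\mapsto A\rho^{1/2}$ identifies $\cF$ with the Hilbert--Schmidt
operators, and takes $1_a$ to the vacuum $\chi_a^{-1/2}(-q)^D$
of~\cite{JM}. Entries are continuous functionals on $\cF$. Bounded
operators on $\cH$ form a dense subspace of $\cF$, and they act boundedly
on $\cF$ by left multiplication.

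Call a matrix \emph{tempered} if it is a finite sum of homogeneous
operators whose norms in degree $d$ are at most $e^{o(d)}$. Tempered
matrices form a $*$-algebra inside $\cF$ which contains the image of $U$.

\begin{lem}\label{lem:inv}
For tempered $A,B$ and $u\in U$, we have $(A,\ad(u)B)=(\ad(u^*)A,B)$.
\end{lem}
\begin{proof}
It is enough to treat $u=t_i$ and $u=e_i$. All traces converge
absolutely, so they are cyclic. The first case holds because $t_i$
commutes with $\rho$. By~\eqref{eq:ad}, the second reduces to
$t_i^{-1}e_i\rho=\rho e_it_i^{-1}$, which holds because $x^2=q^2$.
\end{proof}

\subsection{Type II intertwiners}

A \emph{label} is a triple $\al=(b,\ep,a)$, where $a,b$ are heights with
$|a-b|=1$ and $\ep=\pm$ is the \emph{spin}. Put $\bar\al=(a,-\ep,b)$ and
$s_\al=\ep(b-a)$.

The type II intertwiner $V_\xi\ot V(\la_a)\to V(\la_b)$ has components
\[
\psi_\al(\xi)=\sum_{m\in\Z}\psi_{\al,m}\,\xi^m,\qquad \al=(b,\pm,a),
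\]
where the \emph{mode} $\psi_{\al,m}:V(\la_a)\to V(\la_b)$ has degree $m$.
We extend it by zero to the other summands. The intertwining property
says that $v_\ep\xi^{-m}\mapsto\psi_{(b,\ep,a),m}$ is $U$-linear for the
adjoint action. The intertwiner exists and is unique under the
normalization $\psi_{(b,b-a,a),0}\ket a=\ket b$~\cite{FR,IIJMNT}.
By weights, $\psi_{\al,m}=0$ unless $(-1)^m=s_\al$. We call such pairs
$(\al,m)$ \emph{admissible}.

If $t_iAt_i^{-1}=q^wA$, then~\eqref{eq:ad} gives
$(\ad(y^*)A)^*=-q^w\ad(y)A^*$ for $y=e_i,e_i^*$. It follows that the
operators $x^{-m}\psi_{\al,m}^*$ satisfy the conditions which
characterize the $\psi_{\bar\al,-m}$. Hence
\begin{equation}\label{eq:adj}
\psi_{\al,m}^*=x^m\psi_{\bar\al,-m}.
\end{equation}

A \emph{word} of length $n$ is a sequence $\ba=(\al_1,\dots,\al_n)$ with
$\al_k=(a_{k-1},\ep_k,a_k)$. Its \emph{ends} are $a_0$ and $a_n$. Put
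$\psi_\ba(\xi)=\psi_{\al_1}(\xi_1)\cdots\psi_{\al_n}(\xi_n)$.
A word of length $0$ is a height $a$, and then $\psi_\ba=1_a$.
For fixed heights, let $F(\xi)\in(\C^2)^{\ot n}$ have the components
$\langle a_0|\psi_\ba(\xi)\ket{a_n}$. By the intertwining property and
induction on degrees, every entry of $\psi_\ba(\xi)$ is a combination of
components of $F$ with Laurent polynomial coefficients.

Let $R(\zeta)$ be the matrix which fixes $v_\pm\ot v_\pm$ and satisfies
\[
R(\zeta)\,v_\pm\ot v_\mp=
\frac{q(1-\zeta^2)\,v_\pm\ot v_\mp+(1-q^2)\zeta\,v_\mp\ot v_\pm}
     {1-q^2\zeta^2}.
\]
We also set
\[
\gamma(z)=\frac{\infp{z}}{\infp{q^2z}},\qquad
r(z)=\frac{\infp{z}\infp{q^4z}}{\infp{q^2z}^2}.
\]
The following known results are stated in the principal gradation.

\begin{prop}[\cite{FR,IIJMNT,JM}]\label{pr:II}\
\begin{enumerate}
\item The series $F$ converges for $|\xi_1|\gg\dots\gg|\xi_n|$.
For $1\le k<n$ it satisfies the quantum Knizhnik--Zamolodchikov equation
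\[
F(\xi)=\Big(\prod_{i\le k<j}r(\xi_j^2/\xi_i^2)R_{ij}(\xi_i/\xi_j)\Big)\,
C\,F(\xi_1,\dots,\xi_k,x^{\ell+2}\xi_{k+1},\dots,x^{\ell+2}\xi_n),
\]
where the product is suitably ordered and $C$ is a constant diagonal matrix.
\item For $n=2$, the entries of $\psi_\ba$ are meromorphic on
$(\C^\times)^2$. Moreover $\psi_\ba(\xi_1,\xi_2)$ is a linear combination
of the $\psi_\bb(\xi_2,\xi_1)$ with the same ends, with coefficients
meromorphic in $\xi_1/\xi_2$.
\item Let $\ell=1$, $n=2$ and $\zeta=\xi_2/\xi_1$. The two nonzero
components of $F$ are $\gamma(\zeta^2)/(1-\zeta^2/x^2)$ times $1$ and
$\zeta/x$. With heights omitted, the relation in \textup{(2)} is
\[
\psi_{\ep_1}(\xi_1)\psi_{\ep_2}(\xi_2)=
\frac{\gamma(\zeta^2)}{\zeta\,\gamma(\zeta^{-2})}
\sum_{\ep_1',\ep_2'}R(\zeta^{-1})^{\ep_1'\ep_2'}_{\ep_1\ep_2}\,
\psi_{\ep_2'}(\xi_2)\psi_{\ep_1'}(\xi_1).
\]
\end{enumerate}
\end{prop}

For general $\ell$, the coefficients in (2) are computed in~\cite{IIJMNT}
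in terms of $R$ and elliptic face weights. We shall not need their values.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Boundedness of intertwiners}\label{sec:3}

\subsection{Poles of products}

Let $\Omega_n\subset(\C^\times)^n$ be the domain where
$|\xi_j/\xi_i|<x^{-1}$ for all $i<j$. It contains $\T^n$.

\begin{lem}\label{lem:pole}
The entries of $\psi_\ba(\xi)$ are meromorphic on $\Omega_n$, with at most
simple poles along $\xi_j=\pm x\xi_i$ $(i<j)$. For each label
$\al=(b,\ep,a)$ there is a constant $g_\al$, independent of $\ep$, such that
\begin{equation}\label{eq:res}
\psi_{\bar\al}(\eta/x)\psi_\beta(\xi)
-\delta_{\al\beta}\,\frac{g_\al}{2}
\Big(\frac1{1-\xi/\eta}+\frac{s_\al}{1+\xi/\eta}\Big)1_a
\end{equation}
has holomorphic entries for $0<|\xi/\eta|<x^{-2}$.
\end{lem}
\begin{proof}
Apply Proposition~\ref{pr:II}(1) repeatedly, for all $k$, until the
argument of $F$ lies in the region of convergence. For each pair $i<j$,
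exactly one factor has the unshifted argument. In $\Omega_n$ it has only
the stated poles. In the other factors, $\xi_j/\xi_i$ is replaced by a
number of modulus less than $x^{\ell+1}<x$, so they are holomorphic.
This proves the first statement.

Let $n=2$. By the same equation, the residue of $F$ at $\xi_2/\xi_1=x$
lies in the image of the residue of $R$. This image is spanned by
$v_+\ot v_-+v_-\ot v_+$. In particular, by weights, the residue is zero
unless $a_0=a_2$. Now the residue of the product is an intertwiner
$V_{\xi_1}\ot V_{x\xi_1}\ot V(\la_{a_2})\to V(\la_{a_0})$, and it is
determined by the residue of $F$. The functional
$v_{\ep}\ot v_{\ep'}\mapsto\delta_{\ep,-\ep'}$ on
$V_{\xi_1}\ot V_{x\xi_1}$ is $U$-invariant. So the residue is a multiple
of this functional tensored with the identity. The pole at
$\xi_2/\xi_1=-x$ is obtained from $\psi_\beta(-\xi)=s_\beta\psi_\beta(\xi)$.
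\end{proof}

The exchange relation and the residue formula remain valid for two
adjacent factors of a longer product. To see this, expand in the region
where the other variables are far from these two and from each other.
The coefficients are entries of the twofold product.

By~\eqref{eq:adj}, $\psi_{\bar\al}(\eta/x)=\sum_m\psi_{\al,m}^*\eta^{-m}$.
So the coefficient of $(\xi/\eta)^m$ in~\eqref{eq:res} gives
\begin{equation}\label{eq:lim}
\|\psi_{\al,m}v\|^2\longrightarrow g_\al\|v\|^2
\qquad(m\to+\infty,\ (\al,m)\text{ admissible})
\end{equation}
for every homogeneous $v\in V(\la_a)$.

\subsection{A sum rule}

\begin{thm}\label{thm:bound}
At every level, the modes are bounded and $\|\psi_{\al,m}\|^2\le1+x^{2m}$.
\end{thm}
\begin{proof}
First let $\ell=1$. Take a homogeneous unit vector $v\in V(\la_a)$, and put
$N_m=\sum_\al\|\psi_{\al,m}v\|^2$. With $\zeta=\xi_2/\xi_1$,
equation~\eqref{eq:adj} gives
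\[
B(\zeta):=\sum_\al\langle v,\psi_{\bar\al}(\xi_1)\psi_\al(\xi_2)v\rangle
=\sum_m x^{-m}N_m\zeta^m .
\]
Set $p(\zeta)=(1-\zeta/x)B(\zeta)/\gamma(\zeta^2)$. By
Proposition~\ref{pr:II}(3), this is a rational function whose only
possible pole in $\C^\times$ is $-x$. The eigenvalue of $R(\zeta^{-1})$ on
$v_+\ot v_-+v_-\ot v_+$ is $(1-x\zeta)/(\zeta-x)$. The exchange relation
therefore becomes $p(\zeta)=p(\zeta^{-1})$, and so $p$ is a Laurent
polynomial. By~\eqref{eq:res}, $p(x)$ does not depend on $v$. Since $p=1$
for $v=\ket a$, we have $p(x)=p(x^{-1})=1$.

Now consider the two power series
\begin{align*}
Q(\zeta)&=\frac{1-\zeta^2}{(1-x\zeta)(1-\zeta/x)}
=1+\sum_{m\ge1}(x^m+x^{-m})\zeta^m,\\
w(\zeta)&=\frac{1-\zeta^2}{(1-x\zeta)\gamma(\zeta^2)}
=(1+x\zeta)\sum_{k\ge0}q^{4k}\zeta^{2k}
\prod_{j=1}^k\frac{1-q^{4j-2}}{1-q^{4j}}.
\end{align*}
The last equality is the $q$-binomial theorem. It shows that
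$w=\sum_kw_k\zeta^k$ has $w_0=1$ and $w_k\ge0$.

We have $wB=Q+(p-1)Q$. The second term is a Laurent polynomial which
changes sign under $\zeta\mapsto\zeta^{-1}$. Adding the coefficients of
$\zeta^m$ and $\zeta^{-m}$, we obtain the sum rule
\begin{equation}
\sum_{k\ge0}w_k\big(x^{k-m}N_{m-k}+x^{k+m}N_{-m-k}\big)=x^m+x^{-m}.
\end{equation}
Every term on the left is nonnegative, so $N_m\le1+x^{2m}$. As the modes
are homogeneous, this proves the theorem for $\ell=1$.

For general $\ell$, write $\la_a=\La_i+\nu$ and $\la_b=\La_{1-i}+\nu$ with
$\nu$ dominant. There are isometric, $U$-linear, degree preserving embeddings
\[
\iota_a:V(\la_a)\to V(\La_i)\ot V(\nu),\qquad
\iota_b:V(\la_b)\to V(\La_{1-i})\ot V(\nu).
\]
From~\eqref{eq:ad} we get $\ad(u)(A\ot1)=(\ad(u)A)\ot1$. So, if
$\psi'_{\ep,m}$ denotes the level $1$ mode, the operators
$\iota_b^*(\psi'_{\ep,m}\ot1)\iota_a$ are the modes of a normalized
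intertwiner. By uniqueness they are the $\psi_{(b,\ep,a),m}$, and the
bound is inherited.
\end{proof}

\subsection{Translation of modes}

Products of modes are now known to be tempered, so
Lemma~\ref{lem:inv} applies to them.

\begin{lem}\label{lem:shift}
Let $A$ and $B$ be products of $n$ modes, all of spin $+$. Let $A'$ and
$B'$ be obtained by replacing each $\psi_{\al,m}$ by $\psi_{\al,m+2}$.
Then $(A',B')=(A,B)$.
\end{lem}
\begin{proof}
For fixed heights, the map
\[
v_{\ep_1}\xi_1^{-m_1}\ot\dots\ot v_{\ep_n}\xi_n^{-m_n}\longmapsto
\psi_{\al_1,m_1}\cdots\psi_{\al_n,m_n}
\]
is $U$-linear. The element $u=e_1^ne_0^n$ multiplies $v_+^{\ot n}$ by
$c(\xi_1\cdots\xi_n)^2$, where $c$ is real and nonzero. By unitarity on
$\T^n$, the element $u^*$ multiplies it by $c(\xi_1\cdots\xi_n)^{-2}$.
Hence $\ad(u)B'=cB$ and $\ad(u^*)A=cA'$. Now apply Lemma~\ref{lem:inv}.
\end{proof}

Take $n=1$ and $\al$ of spin $+$. By~\eqref{eq:lim},
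Theorem~\ref{thm:bound} and dominated convergence in the trace, we get
$(\psi_{\al,m},\psi_{\al,m})=g_\al$ for all admissible $m$. Since
$\psi_\al(\xi)\ne0$, it follows that $g_\al>0$. From here on we use the
normalized intertwiners
\[
\Psi_\al(\xi)=g_\al^{-1/2}\psi_\al(\xi),\qquad
\Psi^\dagger_\al(\eta)=\sum_m\Psi_{\al,m}^*\eta^{-m}
=\kappa_\al\Psi_{\bar\al}(\eta/x),
\]
where $\kappa_\al=(g_{\bar\al}/g_\al)^{1/2}$. The product
$\Psi_\al^\dagger(\eta)\Psi_\beta(\xi)$ has the poles shown
in~\eqref{eq:res}, with $g_\al$ replaced by $1$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Fock space of spinons}\label{sec:4}

\subsection{The scattering matrix}

Write the relation of Proposition~\ref{pr:II}(2) as
\begin{equation}\label{eq:S}
\Psi_\ba(\xi_1,\xi_2)=\sum_\bb S_\ba^\bb(\xi_1/\xi_2)\,\Psi_\bb(\xi_2,\xi_1).
\end{equation}

\begin{lem}\label{lem:S}
The products $\Psi_\ba(\xi)$ of length $n$ are linearly independent over
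the meromorphic functions. The matrix $S$ is regular and unitary on $\T$.
\end{lem}
\begin{proof}
Consider
\[
\prod_{k=1}^n2(1-\xi_k/\eta_k)\cdot
\Psi^\dagger_{\al_n}(\eta_n)\cdots\Psi^\dagger_{\al_1}(\eta_1)\,
\Psi_{\ba'}(\xi).
\]
By Lemma~\ref{lem:pole}, this is holomorphic at $\eta=\xi$ for generic
$\xi\in\T^n$. Applying~\eqref{eq:res} from the middle outwards, we find
that its value there is $\delta_{\ba\ba'}1_{a_n}$. This proves the
independence.

For $n=2$, apply~\eqref{eq:S} to the last two factors and its adjoint to
the first two, and then put $\eta=\xi$. The result is
$\delta_{\ba\ba'}=\sum_\bb\overline{S_\ba^\bb}\,S_{\ba'}^\bb$ at generic
points of $\T$. So $S$ is bounded on $\T$ and has no pole there.
\end{proof}

Let $\cK_n$ be the Hilbert space of families $f=(f_\ba)$ of functions in
$L^2(\T^n)$, indexed by the words of length $n$, such that
$f_\ba(\dots,-\xi_k,\dots)=s_{\al_k}f_\ba(\xi)$ for all $k$. For
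admissible $(\al,m)$, let $e_{\al,m}\in\cK_1$ be $\xi^{-m}$ placed in the
component $\al$. The products $e_{\al_1,m_1}\ot\dots\ot e_{\al_n,m_n}$
along words form an orthonormal basis of $\cK_n$. A tensor product whose
heights do not match is understood to be zero. The algebra $U$ acts on
$\cK_n$ pointwise through $V_{\xi_1}\ot\dots\ot V_{\xi_n}$. This is a
unitary action by bounded operators.

For $f\in\cK_n$ define the matrices
\[
\Psi(f;\xi)=\sum_\ba f_\ba(\xi)\Psi_\ba(\xi),\qquad
\Psi[f]=\int_{\T^n}\Psi(f;\xi).
\]
By Lemma~\ref{lem:pole}, each entry of $\Psi[f]$ is a continuous
functional of $f$. Also $\Psi[uf]=\ad(u)\Psi[f]$.

Let the transposition $(k,k+1)$ act on $\cK_n$, in the positions $k$ and
$k+1$, by
\[
f\longmapsto\Big(\sum_\ba S_\ba^\bb(\xi_{k+1}/\xi_k)\,
f_\ba(\xi_{k+1},\xi_k)\Big)_\bb .
\]
This interchanges $\xi_k$ and $\xi_{k+1}$ in $\Psi(f;\xi)$. The linear
independence in Lemma~\ref{lem:S} therefore shows that these operators
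preserve the parity conditions, commute with $U$, and generate an action
of the symmetric group. They are unitary by the same lemma. Let $P$ be
the orthogonal projection onto the invariants. Then $\Psi[Pf]=\Psi[f]$.

\begin{defi}
The \emph{Fock space} is $\cS=\bigoplus_{n\ge0}\cS_n$, where
$\cS_n=P\cK_n$ carries the inner product
$\langle f,f'\rangle=n!\,\langle f,f'\rangle_{L^2}$.
\end{defi}

An element of $\cS_n$ is freely determined by its restriction to
$0<\theta_1<\dots<\theta_n<\pi$, where $\xi_k=e^{i\theta_k}$. So the part
of $\cS$ with ends $b$ and $a$ is the space~\eqref{eq:main}.

\subsection{Action of the modes}

For admissible $(\al,m)$ and $f\in\cS_n$, put
\[
Z_{\al,m}^*f=P(e_{\al,m}\ot f),\qquad
(Z_{\al,m}f)_\bb(\xi_2,\dots,\xi_n)
=n\int_{\xi_1\in\T}\xi_1^m f_{\al\bb}(\xi).
\]
These operators are adjoint to each other. Between $\cS_n$ and
$\cS_{n+1}$ they have norm at most $\sqrt{n+1}$.

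\begin{lem}\label{lem:wick}
Let $\phi_{\al,m}=Z^*_{\al,m}+\kappa_\al x^mZ_{\bar\al,-m}$. For
$f\in\cS_n$ we have the identities of matrices
\[
\Psi_{\al,m}\Psi[f]=\Psi[\phi_{\al,m}f],\qquad
\Psi_{\al,m}^*\Psi[f]=\Psi[\phi_{\al,m}^*f].
\]
\end{lem}
\begin{proof}
The two families of identities are equivalent, because
$\Psi_{\al,m}^*=\kappa_\al x^m\Psi_{\bar\al,-m}$ and
$\kappa_\al\kappa_{\bar\al}=1$. We prove the second.

Fix $\xi\in\T^n$ with distinct $\xi_k^2$. Entry by entry,
\[
\Psi^*_{\al,m}\Psi(f;\xi)=
\oint\eta^m\,\Psi_\al^\dagger(\eta)\Psi(f;\xi)\,\frac{d\eta}{2\pi i\eta},
\]
taken over a large circle. Shrink the circle to $|\eta|=x$, so that
$\eta/x\in\T$. After integration over $\xi$, the new contour contributes
$\kappa_\al x^m\Psi[e_{\bar\al,-m}\ot f]$. By Lemma~\ref{lem:pole}, the
only poles crossed are $\eta=\pm\xi_k$. Since $(-1)^m=s_\al$, the two
residues for $k=1$ add up to
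\[
\xi_1^m\sum_\bb f_{\al\bb}(\xi)\,\Psi_\bb(\xi_2,\dots,\xi_n).
\]
The integrand is symmetric in $\xi$, so each $k$ contributes the same
amount after integration. Together the poles give $\Psi[Z_{\al,m}f]$.
\end{proof}

Let $\cP_n\subset\cK_n$ be the span of the basis vectors in which all
spins are $+$. Its closure is the subspace of highest weight $n$, which
$P$ preserves. If $\al$ has spin $+$, then $Z_{\bar\al,-m}$ kills
$P\cP_n$. Hence Lemma~\ref{lem:wick} gives
\begin{equation}\label{eq:ext}
\Psi[e_{\al_1,m_1}\ot\dots\ot e_{\al_n,m_n}]
=\Psi_{\al_1,m_1}\cdots\Psi_{\al_n,m_n}
\quad\text{if all spins are $+$.}
\end{equation}

\begin{lem}\label{lem:dense}
The subspace $U\cP_n$ is dense in $\cK_n$.
\end{lem}
\begin{proof}
Let $f$ be orthogonal to $U\cP_n$. For each $u\in U$, the components of
$u^*f$ with all spins $+$ vanish almost everywhere. Now $U$ has countable
dimension and $V_{\xi_1}\ot\dots\ot V_{\xi_n}$ is irreducible, so $f=0$
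almost everywhere.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Isomorphism from $\cS$ to $\cF$}\label{sec:5}

We can now state the main result.

\begin{thm}\label{thm:main}
Let $\ell\ge1$ and $-1<q<0$. The $U$-linear maps $f\mapsto\Psi[f]$ on the
spaces $\cS_n$ define a unitary isomorphism from $\cS$ onto $\cF$.
In particular, $\cF_{ba}$ has the decomposition~\eqref{eq:main}, and for
every $A\in\cF$,
\begin{equation}\label{eq:pars}
\tr(\rho A^*A)=\sum_{n\ge0}\frac1{n!}\sum_{\ba}\int_{\T^n}
\big|\tr\big(\rho A^*\Psi_{\al_1}(\xi_1)\cdots\Psi_{\al_n}(\xi_n)\big)\big|^2 .
\end{equation}
\end{thm}

The traces on the right are the form factors of $A$. They are finite sums
if $A$ involves only finitely many degrees. For such $A$,
formula~\eqref{eq:pars} is Parseval's identity for the isomorphism. It
shows that the form factors of a general $A$ exist as $L^2$ limits over
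truncations, and it extends to them by continuity.

\begin{proof}
We proceed in four steps.

\medskip\noindent\emph{Scalar products of extremal components.}
We claim that
\begin{equation}\label{eq:iso}
(\Psi[f],\Psi[f'])=\langle Pf,Pf'\rangle
\end{equation}
for $f,f'\in\cP_n$. We may assume that both are basis vectors. Let
$f=e_{\al_1,m_1}\ot\dots\ot e_{\al_n,m_n}$, with right end $a$. Put
$f_M=(\xi_1\cdots\xi_n)^{-2M}f$, and define $f'_M$ likewise. Neither side
of~\eqref{eq:iso} changes when $f,f'$ are replaced by $f_M,f'_M$. For the
left side this follows from~\eqref{eq:ext} and Lemma~\ref{lem:shift}.
For the right side it holds because the multiplier is symmetric and has
modulus $1$.

By Lemma~\ref{lem:wick},
\[
\Psi[f_M]^*\Psi[f'_M]
=\Psi\big[\phi^*_{\al_n,m_n+2M}\cdots\phi^*_{\al_1,m_1+2M}Pf'_M\big].
\]
On each $\cS_k$ we have $\phi^*_{\al,m+2M}=Z_{\al,m+2M}+O(x^{2M})$ in
operator norm. So, up to an error $O(x^{2M})$ in
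$\cS_0\oplus\dots\oplus\cS_{2n}$, the vector in brackets is
$\langle Pf,Pf'\rangle$ times the basis vector of $\cS_0$ of height $a$.
Entries of $\Psi[\,\cdot\,]$ are continuous on this space. Hence, for each
homogeneous $v$,
\[
\big\langle\Psi[f_M]v,\Psi[f'_M]v\big\rangle\longrightarrow
\langle Pf,Pf'\rangle\,\|1_av\|^2\qquad(M\to+\infty).
\]
By Theorem~\ref{thm:bound}, the operators $\Psi[f_M]$ and $\Psi[f'_M]$ are
bounded uniformly in $M\ge0$. We may therefore pass to the limit inside
the trace against $\rho$. Since $\tr(\rho1_a)=1$, this proves~\eqref{eq:iso}.

\medskip\noindent\emph{Scalar products in general.}
Let $f\in\cP_n$ and $f'\in\cP_{n'}$ with $n\ge n'$, and let $u,u'\in U$.
The matrices $\Psi[uf]$ and $\Psi[u'f']$ are tempered. By
Lemma~\ref{lem:inv},
\[
(\Psi[uf],\Psi[u'f'])=(\Psi[f],\Psi[u^*u'f']).
\]
Only the component of $u^*u'f'$ of weight $n$ contributes. It is zero if
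$n>n'$, and it belongs to $\cP_n$ if $n=n'$. The same reduction applies
to $\langle Puf,Pu'f'\rangle$. So~\eqref{eq:iso} holds on
$\bigoplus_nU\cP_n$. By Lemma~\ref{lem:dense} we obtain an isometry
$J:\cS\to\cF$. It agrees with $\Psi[\,\cdot\,]$ on all of $\cS_n$, because
the entries of both are continuous.

\medskip\noindent\emph{Irreducibility.}
Let $\cA$ be the algebra generated by the modes and the projections $1_a$.
It consists of bounded operators. It is stable under $\ad(U)$ and,
by~\eqref{eq:adj}, under adjoints.

We first show that $\ket0$ is a cyclic vector. The space $\cA\ket0$
contains every $\ket a$, by the normalization of the intertwiners. It also
contains $\psi_{(0,+,1),1}\ket1$. This vector is nonzero, since $e_0$
sends it to $\psi_{(0,-,1),0}\ket1=\ket0$. The degree $1$ subspace of
$V(\la_0)$ is spanned by $e_0^*\ket0$, so $e_0^*\ket0\in\cA\ket0$.
The elements $e_0,e_1,e_1^*$ kill $\ket0$. For $y=e_i,e_i^*$ and $A\in\cA$
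we therefore have
\[
yA\ket0=(\ad(y)A)\ket0+(\ad(t_i)A)\,y\ket0\in\cA\ket0 .
\]
Thus $\cA\ket0$ is a $U$-submodule, and it equals $\bigoplus_aV(\la_a)$.

Let $X$ be a bounded operator commuting with $\cA$. Since $\cA$ is graded,
each homogeneous component $X_m$ commutes with $\cA$. For $m<0$ it kills
the cyclic vector, so $X_m=0$. Taking adjoints gives $X_m=0$ for $m>0$.
Finally $X_0$ commutes with $1_0$, so $X_0\ket0\in\C\ket0$ and $X$ is a
scalar.

\medskip\noindent\emph{Surjectivity.}
The image of $J$ is closed, and it contains $\cA$ by Lemma~\ref{lem:wick}.
By the previous step and the density theorems of von Neumann and
Kaplansky, every bounded operator on $\cH$ is the strong limit of a
bounded net in $\cA$. As $\rho$ has finite trace, such a net converges in
$\cF$. So the image of $J$ contains all bounded operators, and it is
therefore $\cF$.
\end{proof}

We identify $\cS$ with $\cF$ from now on.

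%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Spectrum of the infinite chain}\label{sec:6}

We now bring in the $(\ell+1)$-dimensional type I intertwiners and relate
$\cF$ to the spin chain itself. Write $W_\zeta=V^{(\ell)}_\zeta$ and $W=W_1$.
For $\zeta\in\T$, let $\check R(\zeta):W_\zeta\ot W\to W\ot W_\zeta$ be the
isomorphism fixing $v_0\ot v_0$. It is rational in $\zeta$, it is unitary
by Schur's lemma, and $\check R(1)=1$. Define a Hermitian matrix $h$ by
\[
\check R(e^{i\theta})=1-i\theta h+O(\theta^2).
\]
The spin $\ell/2$ XXZ chain has a copy of $W$ at each site $j\in\Z$, and
the formal Hamiltonian $H=\sum_jh_{j+1,j}$. Sites are numbered from right
to left.

A state $\omega$ on the local observables is a \emph{ground state} if
$\omega(A^*[H,A])\ge0$ for all local $A$. Let $(\Pi,\Omega)$ be its GNS
representation. The operator $\Pi(A)\Omega\mapsto\Pi([H,A])\Omega$ is
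essentially self-adjoint, because local observables are analytic for the
dynamics~\cite[Section 6.2]{BR}. Its closure is the \emph{Hamiltonian in
the state} $\omega$.

\subsection{The transfer matrix}

For $\al=(b,\ep,a)$ put $\sigma\al=(\ell-b,\ep,\ell-a)$, and let
\[
\tau(\xi)=\xi^{-1}\,
\frac{\infp{q\xi^2}\infp{q^3\xi^{-2}}}{\infp{q\xi^{-2}}\infp{q^3\xi^2}}.
\]
This odd function has modulus $1$ on $\T$. It is holomorphic for
$x^{1/2}<|\xi|<x^{-3/2}$, and it vanishes at $\xi^2=q^{-1}$.

\begin{prop}[\cite{IIJMNT}, and \cite{JM} for $\ell=1$]\label{pr:I}
There are intertwiners
\[
\Phi(\zeta):V(\la_a)\to V(\la_{\ell-a})\ot W_\zeta,\qquad
\Phi'(\zeta):V(\la_{\ell-a})\ot W_\zeta\to V(\la_a),
\]
unique up to scalars. Normalize them so that their entries between highest
weight vectors do not depend on $\zeta$. For $\zeta,\xi\in\T$, the entries
of the products below converge absolutely, and the following hold on each
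summand.
\begin{enumerate}
\item $\Phi'(\zeta)\Phi(\zeta)$ and $\Phi(\zeta)\Phi'(\zeta)$ are nonzero scalars.
\item $(\Phi(1)\ot1)\Phi(\zeta)$ is a scalar multiple of
$(1\ot\check R(\zeta))(\Phi(\zeta)\ot1)\Phi(1)$.
\item $(\Psi_{\sigma\al}(\xi)\ot1)\Phi(\zeta)
=c_\al\,\tau(\xi/\zeta)\,\Phi(\zeta)\Psi_\al(\xi)$, where the constant
$c_\al$ depends only on the heights in $\al$.
\end{enumerate}
\end{prop}

For $\zeta\in\T$, the formal adjoint of $\Phi(\zeta)$ is a multiple of
$\Phi'(\zeta)$, by uniqueness. By (1), we may thus rescale $\Phi(\zeta)$ to
be a unitary operator $\cH\to\cH\ot W_\zeta$. Then
\[
T_\zeta(A)=\Phi(\zeta)^*(A\ot1)\Phi(\zeta)
\]
is a $*$-endomorphism of the algebra $B(\cH)$ of bounded operators, with
$T_\zeta(1_a)=1_{\ell-a}$. Up to a shift of the spectral parameter, it is
the transfer matrix of~\cite{IIJMNT,JM}.

\begin{prop}\label{pr:T}
For $\zeta\in\T$, the map $T_\zeta$ extends to a unitary operator on
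$\cF$. On $\cS_n$ it is the restriction of the operator
\[
(M_\zeta f)_\ba(\xi)=
\prod_{k=1}^nc_{\al_k}\tau(\xi_k/\zeta)\cdot f_{\sigma\ba}(\xi).
\]
\end{prop}
\begin{proof}
We first show that $T_\zeta$ is isometric. Write
$\tr(\rho\,T_\zeta(A))=\tr(\rho'A)$. Here $\rho'$ is positive, commutes
with each $1_a$, and has trace $1$ on each $\cH_a$. If $A$ involves
finitely many degrees, then $T_\zeta(\ad(u)A)=\ad(u)T_\zeta(A)$ as
matrices. The homogeneous components of $T_\zeta(A)$ are tempered and the
identity operator is $\ad$-invariant. So, by Lemma~\ref{lem:inv}, the
functional $A\mapsto\tr(\rho'A)$ is $\ad$-invariant on such $A$.
By~\eqref{eq:ad}, this says that $\rho'$ commutes with $t_i$ and that
$\rho'y=t_i^{-1}yt_i\,\rho'$ for $y=e_i,e_i^*$. The same relations hold
for $\rho$. Hence $\rho^{-1}\rho'$ commutes with $U$ and is a scalar on
each $V(\la_a)$. Comparing traces gives $\rho'=\rho$, so $T_\zeta$ is
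isometric.

Write $\tau(\xi)=\sum_k\tau_k\xi^k$. Proposition~\ref{pr:I}(3) gives
\[
T_\zeta(\Psi_{\sigma\al,m})=c_\al\sum_k\tau_k\zeta^{-k}\Psi_{\al,m-k}.
\]
This series converges in operator norm by Theorem~\ref{thm:bound}, since
$\tau$ is holomorphic near $1\le|\xi|\le x^{-1}$. Taking norms in $\cF$
shows that $|c_\al|=1$. So $M_\zeta$ is unitary on $\cK_n$, and it
commutes with $U$.

By Lemma~\ref{lem:wick}, $\cS_0\oplus\dots\oplus\cS_n$ is the closed span
of the products of at most $n$ modes. The component in $\cS_n$ of a
product of $n$ modes is $P$ applied to the corresponding basis vector.
Since $T_\zeta$ is multiplicative, we obtain for $f\in\cK_n$
\[
T_\zeta Pf=PM_\zeta f+(\text{terms with fewer than $n$ spinons}).
\]
For $f\in\cP_n$ there are no lower terms, by~\eqref{eq:ext}. As $T_\zeta$
is isometric, $M_\zeta^*PM_\zeta=P$ on the subspace of highest weight.
Both sides commute with $U$, so they agree on $\cK_n$ by
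Lemma~\ref{lem:dense}. Thus $M_\zeta$ commutes with $P$. Comparing norms
again, we see that the lower terms vanish for every $f$.
\end{proof}

\subsection{Local observables}

Applying $\Phi(1)$ a total of $N$ times gives a unitary operator
$\Phi_N:\cH\to\cH\ot W^{\ot N}$. The factors $W$ are the sites
$N,\dots,1$. For an observable $A$ on these sites, put
\[
\pi(A)=\Phi_N^*(1\ot A)\Phi_N .
\]
This does not depend on $N$, and it commutes with each $1_a$. If
$\mathsf s$ is the shift of sites $j\mapsto j+1$, then
$T_1(\pi(A))=\pi(\mathsf sA)$. Let $\pi(A)$ act on $\cF$ by left
multiplication. For an arbitrary local observable, the operator
\[
\Pi(A)=T_1^{-k}\,\pi(\mathsf s^kA)\,T_1^k
\]
is independent of $k$ for large $k$. This defines a representation of the
two-sided chain on each $\cF_{ba}$. We set $\omega_a(A)=(1_a,\Pi(A)1_a)$.

\begin{lem}\label{lem:cyc}
The vector $1_a$ is cyclic for $\Pi$ in $\cF_{aa}$.
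\end{lem}
\begin{proof}
We show that the commutant of $\pi$ in $B(\cH)$ is spanned by the $1_a$.
The lemma then follows from the density theorems, as before. Since
$\Phi_N$ is unitary, this commutant is $\bigcap_NT_1^N(B(\cH))$.

Let $X$ be any bounded operator and let $f$ be its component in $\cS_n$.
Write $f=\sum_mf_m$, where $f_m$ comes from the degree $m$ part of $X$.
Then $f_m$ is homogeneous of degree $-m$ in $\xi$. Both $X$ and $X^*$
belong to $\cF$, and this gives $\sum_m(1+x^{2m})\|f_m\|^2<\infty$.
So, for almost all $\xi$, the function $z\mapsto f(z\xi_1,\dots,z\xi_n)$
on $\T$ is the boundary value of a function of Hardy class $H^2$ on the
annulus $1<|z|<x^{-1}$.

Now let $X$ be in the commutant and let $n\ge1$. For every $N$,
Proposition~\ref{pr:T} shows that $f$ is $\prod_k\tau(\xi_k)^N$ times
another function with the same property. The function $\prod_k\tau(z\xi_k)$
is holomorphic on the closed annulus and has a zero on $|z|=x^{-1/2}$.
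Hence $f(z\xi)$ has a zero of infinite order, and $f=0$. Therefore
$X\in\cS_0$.
\end{proof}

\subsection{The Hamiltonian}

The energy of one spinon is
\[
E(\xi)=-\xi\frac{\tau'(\xi)}{\tau(\xi)}
=\sum_{k\in\Z}\frac{2q^k}{1+q^{2k}}\,\xi^{2k}.
\]
This is the Fourier series of a multiple of Jacobi's function
$\operatorname{dn}$. Its range on $\T$ is $[E_-,E_+]$, where
$E_\pm=\big(\sum_{k\in\Z}(\pm x)^{k^2}\big)^2>0$. Let $\mathbf E$ be the
self-adjoint operator on $\cS$ that multiplies $\cS_n$ by
$E(\xi_1)+\dots+E(\xi_n)$.

\begin{thm}\label{thm:chain}
Let $\ell\ge1$, $-1<q<0$ and $0\le a\le\ell$. Then $\omega_a$ is a ground
state of $H$. Its GNS space is the space~\eqref{eq:main} with $b=a$, and
the Hamiltonian in this state is $\mathbf E$. In particular, apart from
the simple eigenvalue $0$, the spectrum is purely absolutely continuous
and equals
\[
\bigcup_{n=2,4,6,\dots}[\,nE_-,\,nE_+\,].
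\]
\end{thm}
\begin{proof}
Let $A$ be supported on the sites $1,\dots,N-2$, and let
$\zeta=e^{i\theta}$. Put $A'=\mathsf sA$. By definition,
$T_\zeta(\pi(A))=Y^*A'Y$, where $Y=(\Phi_N\ot1)\Phi(\zeta)$. Using
Proposition~\ref{pr:I}(2) $N$ times, we have, up to a phase on each $\cH_a$,
\[
Y=\check R_{2,1}(\zeta)\cdots\check R_{N+1,N}(\zeta)\,
(\Phi(\zeta)\ot1)\Phi_N .
\]
Conjugation by the product of $\check R$-matrices takes $A'$ to
$A'+i\theta[H,A']+O(\theta^2)$. The first two terms act trivially on the
site $N+1$, so $\Phi(\zeta)$ cancels from them. Hence, in operator norm,
\[
T_\zeta(\pi(A))=\pi(A')+i\theta\,\pi([H,A'])+O(\theta^2).
\]
It follows that $T_\zeta T_1^{-1}\,\Pi(A')1_a$ has the derivative
$i\,\Pi([H,A'])1_a$ at $\theta=0$.

On the other hand, by Proposition~\ref{pr:T}, $T_\zeta T_1^{-1}$ is
multiplication by $\prod_k\tau(\xi_k/\zeta)/\tau(\xi_k)$. On each $\cS_n$
its derivative at $\theta=0$ is $i\mathbf E$. Comparing components, we find
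that $\Pi(A')1_a$ is in the domain of $\mathbf E$ and that
\[
\mathbf E\,\Pi(A')1_a=\Pi([H,A'])1_a .
\]
Since $\mathbf E$ commutes with $T_1$, this holds for every local
observable $A'$. As $\mathbf E\ge0$, the state $\omega_a$ is a ground
state. By Lemma~\ref{lem:cyc} its GNS space is $\cF_{aa}$, and by
essential self-adjointness its Hamiltonian is $\mathbf E$.

Theorem~\ref{thm:main} gives the decomposition of $\cF_{aa}$. Closed
walks of length $n$ exist exactly when $n$ is even. For $n>0$ the
function $\sum_kE(\xi_k)$ is real analytic and not constant, so
multiplication by it has absolutely continuous spectrum.
\end{proof}

To close, we write out the case $\ell=1$. Here
\[
h=\frac{q}{1-q^2}\big(\sigma^x\ot\sigma^x+\sigma^y\ot\sigma^y
+\Delta(\sigma^z\ot\sigma^z-1)\big),\qquad \Delta=\frac{q+q^{-1}}2,
\]
so $H$ is the usual XXZ Hamiltonian, up to a positive factor and a
constant, and every anisotropy $\Delta<-1$ occurs. For an observable $A$
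on the positive sites, let $F^A_\ba(\xi)=\tr(\rho\,\pi(A)^*\Psi_\ba(\xi))$.
The two theorems give the dynamical correlation functions of the infinite
chain, for all real $t$, as the absolutely convergent series
\[
\omega_a\big(A^*e^{itH}Be^{-itH}\big)=
\sum_{n\text{ even}}\frac1{n!}\sum_\ba\int_{\T^n}
e^{it(E(\xi_1)+\dots+E(\xi_n))}\,F^A_\ba(\xi)\,\overline{F^B_\ba(\xi)},
\]
where $\ba$ runs over the words with both ends $a$.

The normalizations can be checked on the projection onto $\ket0$. We have
$g_\al=\gamma(q^2)$ and $\chi_0=1/\infp{q^2}$, and~\eqref{eq:pars} becomes
\[
\frac1{\infp{q^2}}=1+\frac{q^2+q^4}{2\gamma(q^2)^2}
\int_{z\in\T}\Big|\frac{\gamma(z)}{1-q^2z}\Big|^2+\cdots .
\]
The left side is $1+q^2+q^4+2q^6+O(q^8)$, and the two-spinon term is
$q^2+q^4+2q^6+O(q^8)$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\begin{thebibliography}{99}

\bibitem{BT} D.~Babbitt and L.~Thomas,
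\emph{Ground state representation of the infinite one-dimensional
Heisenberg ferromagnet. II. An explicit Plancherel formula},
Comm. Math. Phys. \textbf{54} (1977), 255--278.

\bibitem{BR} O.~Bratteli and D.~W.~Robinson,
\emph{Operator algebras and quantum statistical mechanics 2},
2nd ed., Springer, 1997.

\bibitem{CP} V.~Chari and A.~Pressley,
\emph{Quantum affine algebras},
Comm. Math. Phys. \textbf{142} (1991), 261--283.

\bibitem{DFJMN} B.~Davies, O.~Foda, M.~Jimbo, T.~Miwa, and A.~Nakayashiki,
\emph{Diagonalization of the XXZ Hamiltonian by vertex operators},
Comm. Math. Phys. \textbf{151} (1993), 89--153.

\bibitem{Et} P.~Etingof,
\emph{On spectral theory of quantum vertex operators},
arXiv:hep-th/9410208.

\bibitem{FT} L.~D.~Faddeev and L.~A.~Takhtajan,
\emph{What is the spin of a spin wave?},
Phys. Lett. A \textbf{85} (1981), 375--377.

\bibitem{FHM} B.~Feigin, J.~Hong, and T.~Miwa,
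\emph{A construction of level $1$ irreducible modules for
$U_q(\widehat{\mathfrak{sp}}_4)$ using level $2$ intertwiners for
$U_q(\slth)$}, arXiv:math/0201124.

\bibitem{FJKMMT} B.~Feigin, M.~Jimbo, M.~Kashiwara, T.~Miwa, E.~Mukhin,
and Y.~Takeyama,
\emph{A functional model for the tensor product of level $1$ highest and
level $-1$ lowest modules for the quantum affine algebra $U_q(\slth)$},
European J. Combin. \textbf{25} (2004), 1197--1229.

\bibitem{FR} I.~B.~Frenkel and N.~Yu.~Reshetikhin,
\emph{Quantum affine algebras and holonomic difference equations},
Comm. Math. Phys. \textbf{146} (1992), 1--60.

\bibitem{IIJMNT} M.~Idzumi, K.~Iohara, M.~Jimbo, T.~Miwa, T.~Nakashima,
and T.~Tokihiro,
\emph{Quantum affine symmetry in vertex models},
Internat. J. Modern Phys. A \textbf{8} (1993), 1479--1511.

\bibitem{JM} M.~Jimbo and T.~Miwa,
\emph{Algebraic analysis of solvable lattice models},
CBMS Regional Conf. Ser. in Math., vol.~85, Amer. Math. Soc., 1995.

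\bibitem{Ka} M.~Kashiwara,
\emph{On crystal bases of the $q$-analogue of universal enveloping algebras},
Duke Math. J. \textbf{63} (1991), 465--516.

\bibitem{Le} G.~Lechner,
\emph{Construction of quantum field theories with factorizing S-matrices},
Comm. Math. Phys. \textbf{277} (2008), 821--860.

\bibitem{LW} R.~Longo and E.~Witten,
\emph{An algebraic construction of boundary quantum field theory},
Comm. Math. Phys. \textbf{303} (2011), 213--232.

\bibitem{NY} A.~Nakayashiki and Y.~Yamada,
\emph{Crystallizing the spinon basis},
Comm. Math. Phys. \textbf{178} (1996), 179--200.

\bibitem{Re} N.~Reshetikhin,
\emph{S-matrices in integrable models of isotropic magnetic chains. I},
J. Phys. A \textbf{24} (1991), 3299--3309.

\bibitem{Sc} B.~Schroer,
\emph{Modular localization and the bootstrap-formfactor program},
Nuclear Phys. B \textbf{499} (1997), 547--568.

\bibitem{Wa} A.~Wassermann,
\emph{Operator algebras and conformal field theory. III},
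Invent. Math. \textbf{133} (1998), 467--538.

\end{thebibliography}

\end{document}
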